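\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pan}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bd}{\mathbf d}
\newcommand{\an}{\mathrm{an}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{qu}[equation]{Question}
\theoremstyle{definition}
\newtheorem{exs}[equation]{Examples}

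\title[Nonsingular forms over $p$-adic function fields]{Zeros of nonsingular forms over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E76, 11D88, 12J10, 14G22, 14M22}
\keywords{Ax--Kochen theorem, function field in one variable, $R$-equivalence, patching, rationally connected variety}

\begin{document}

\begin{abstract}
The Ax--Kochen theorem provides a nontrivial zero for every form of degree $d$ in more than $d^2$ variables over a $p$-adic field, once $p$ is large in terms of $d$. We prove the analogous statement, with the optimal bound $d^3$, for nonsingular forms over function fields of $p$-adic curves. The exceptional primes depend neither on the curve nor on the coefficients. We also show that, for large $p$, $R$-equivalence is trivial on a smooth hypersurface of degree $d$ in more than $d^2$ variables over a $p$-adic field, whatever its reduction. The proofs combine patching on the Berkovich line with a theorem on degenerations of rationally connected varieties over pseudo-algebraically closed fields.
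\end{abstract}

\maketitle

\section{Introduction}

In 1935, Claude Chevalley and Ewald Warning proved that a form of degree $d$ in more than $d$ variables over a finite field has a nontrivial zero. In 1952, Serge Lang \cite{Lan52}, developing a method of Chiungtze Tsen, showed that such a bound gets multiplied by $d$ with each transcendental element adjoined to the field. He also obtained the bound $d^2$ for $\FF_p(\!(t)\!)$, and hence the bound $d^3$ for function fields in one variable over $\FF_p(\!(t)\!)$.

Emil Artin had conjectured that the bound $d^2$ holds over $\QQ_p$ as well. In 1965, James Ax and Simon Kochen \cite{AK65} confirmed this for all primes outside a finite set depending on $d$. One year later, Guy Terjanian \cite{Ter66} found a quartic form in $18$ variables over $\QQ_2$ with no nontrivial zero, so that exceptional primes do occur.

By a \emph{$p$-adic function field} we mean a finite extension of $\QQ_p(u)$, where $u$ is a variable. The results above lead to the following problem.

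\begin{qu}\label{Q:main}
Let $d$ be given and let $p$ be large in terms of $d$. Does every form of degree $d$ in more than $d^3$ variables over a $p$-adic function field have a nontrivial zero?
\end{qu}

The transfer principle of Ax, Kochen and Ershov does not decide this. To state the problem over $\QQ_p$ one has to bound the degrees in $u$ of the coefficients, and the exceptional primes then depend on that bound; see \cite{Zah05}. Already the case $d=2$ remained open for a long time. It was settled for odd $p$ by Raman Parimala and Venapally Suresh \cite{PS10}. David Harbater, Julia Hartmann and Daniel Krashen \cite{HHK09} gave another proof by patching, and David Leep \cite{Lee13}, using work of Roger Heath-Brown \cite{HB10}, covered all $p$. These proofs rely on features of quadratic forms, namely cohomological invariants, the transitive action of the orthogonal group, and descent along extensions of odd degree. We know of no published answer to Question~\ref{Q:main} for any $d\geq3$, even for nonsingular forms. We refer to \cite{Pum17} for diagonal forms and to \cite{Wit22} for a survey including rational points over these fields.

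Our main result answers the question for nonsingular forms of every degree.

\begin{thm}[Corollary~\ref{C:forms}]\label{T:A}
For every $d$ there exists $p_0(d)$ such that, for all primes $p>p_0(d)$, every nonsingular form of degree $d$ in more than $d^3$ variables over a $p$-adic function field has a nontrivial zero.
\end{thm}

The bound $d^3$ is optimal for all $d$ and $p$, and the restriction on $p$ cannot be dropped (Examples~\ref{E:sharp}). Theorem~\ref{T:main} gives the corresponding statement for smooth complete intersections, together with weak approximation at all closed points of the curve. Our proof does not cover singular forms, and it gives no explicit value for $p_0(d)$.

For large $p$, zeros exist over all relevant completions of the function field. The difficulty is to join them. We do this on the Berkovich projective line, cut at points of type~$3$, which is the setting introduced by Vler\"e Mehmeti \cite{Meh19} for homogeneous spaces. In place of a group action we use the very free rational curves constructed by J\'anos Koll\'ar \cite{Kol04}. It then suffices that the local points be $R$-equivalent where they meet (Theorem~\ref{T:patch}). For torsors, such a role of $R$-equivalence is known from \cite{CHHKPS22}. Most of our work goes into the following statement, whose case $r=2$ applies at the points of type~$3$.

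\begin{thm}[Theorem~\ref{T:local}]\label{T:B}
Let $r\in\{1,2\}$ and $n>d^{r+1}$, and let $p$ be large in terms of $n$ and $d$. Let $L$ be a field of characteristic $0$, complete for a real valuation with value group isomorphic to $\ZZ^r$ and with finite residue field of characteristic $p$. Then every smooth hypersurface of degree $d$ in $\PP^{n-1}_L$ has exactly one $R$-equivalence class of $L$-points.
\end{thm}

For $r=1$ this concerns $p$-adic fields, where the problem is discussed by Jean-Louis Colliot-Th\'el\`ene in \cite[\S12.6]{CT11}. The conclusion was known in the case of good reduction, by Koll\'ar and Endre Szab\'o \cite[Theorem 8]{KS03}, and for cubic forms in at least $12$ variables, for all $p$, by David Madore \cite{Mad08}.

Joining two points by a pair of lines would require about $d^{r+2}$ variables. To save the factor $d$ we proceed in two steps. In Section~\ref{S:pac} we show that, over a pseudo-algebraically closed field $k$ of characteristic $0$, any two rational points of a degeneration of rationally connected varieties are $R$-equivalent. This refines the existence of such points, due to Koll\'ar \cite{Kol07} and to Amit Hogadi and Chenyang Xu \cite{HX09}, and we follow the latter in the use of the minimal model program. By the method of Tsen and Lang, it gives the conclusion of Theorem~\ref{T:B} over extensions of $k$ of transcendence degree $r$.

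This argument does not bound the degrees of the connecting curves, so its conclusion cannot simply be transferred by model theory. In Sections~\ref{S:annuli} and~\ref{S:compare} we therefore prove that $R$-equivalence in a family depends periodically on the values of the parameters. Here we use weak toroidalization and a logarithmic Hensel lemma, as Jan Denef \cite{Den16} does in his geometric proof of the Ax--Kochen theorem.

\section{Preliminaries}

A \emph{variety} is an integral separated scheme of finite type over a field. In characteristic $0$ we call it \emph{rationally connected} if it is geometrically integral and geometrically birational to a smooth projective rationally connected variety; this includes a point. Our reference for these varieties is \cite{Kol96}.

Let $Z$ be a projective scheme over a field $k$. \emph{$R$-equivalence}, written $\sim$, is the equivalence relation on $Z(k)$ generated by the pairs $(g(0),g(\infty))$ for $k$-morphisms $g\colon\PP^1\to Z$. We call $Z$ \emph{$R$-connected} if $Z(k)$ consists of exactly one class. In characteristic $0$, a birational morphism of smooth projective varieties induces a bijection on $R$-equivalence classes \cite[Prop.~10]{CTS77}.

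For a valued field $(H,v)$ we write $\cO_H$, $\fm_H$, $Hv$ and $vH$ for the valuation ring, its maximal ideal, the residue field and the value group. We set
\[G_H=H^\times/(1+\fm_H).\]
By a \emph{complete field} we mean a field of characteristic $0$, complete for a nontrivial real valuation $v=-\log|\cdot|$ whose value group has finite rational rank. A real number $\rho>0$ is \emph{irrational for $H$} if $\log\rho\notin\QQ\cdot vH$. Such numbers are dense in $\RR_{>0}$. Recall that the rational points of a smooth scheme over a henselian field of rank $1$ are dense in its points over the completion.

Let $Y$ be smooth and projective. A morphism $g\colon\PP^1\to Y$ is \emph{very free} if $g^*T_Y$ is ample. On the scheme of very free morphisms, the map $g\mapsto(g(0),g(\infty))$ to $Y\times Y$ is smooth \cite[II.3.5]{Kol96}.

\begin{prop}[Koll\'ar]\label{P:free}
Let $Y$ be a smooth projective rationally connected variety over a complete field $H$. If $x\sim y$ in $Y(H)$, then there is a very free $H$-morphism $g\colon\PP^1\to Y$ with $g(0)=x$ and $g(\infty)=y$. The $R$-equivalence classes are open in $Y(H)$.
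\end{prop}
\begin{proof}
Apply \cite[Theorem 23]{Kol04} to two distinct points of $Y\times\PP^3$ above $x$ and $y$, and project to $Y$. Openness follows from the case $x=y$ and the implicit function theorem.
\end{proof}

An ordered abelian group $\Gamma\neq0$ is \emph{regularly dense} if $m\Gamma$ meets every interval $(\alpha,\beta)$ with $\alpha<\beta$, for every $m\geq1$.

\begin{thm}[Ax, Kochen, Ershov; Robinson, Zakon]\label{T:AKE}\quad
\begin{enumerate}[$(a)$]
\item Two henselian valued fields of residue characteristic $0$ are elementarily equivalent if their residue fields and their value groups are. An extension of such fields is elementary if the extensions of residue fields and of value groups are.
\item Let $\Gamma_0$ and $\Gamma$ be regularly dense, with $[\Gamma_0:\ell\Gamma_0]=[\Gamma:\ell\Gamma]<\infty$ for all primes $\ell$. Then they are elementarily equivalent. If $\Gamma_0$ is a pure subgroup of $\Gamma$, then the inclusion is elementary.
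\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Sect.~4.6]{PD11} and \cite{RZ60}.
\end{proof}

For the rest of the article we fix $n$ and a tuple $\bd=(d_1,\dots,d_s)$ of integers $d_i\geq2$. We set $\|\bd\|_j=d_1^j+\dots+d_s^j$ and assume that $n>\|\bd\|_2$. A \emph{system} consists of forms $f_1,\dots,f_s$ of degrees $d_1,\dots,d_s$ in $n$ variables. A \emph{smooth complete intersection} will always be a smooth subscheme of $\PP^{n-1}$ of codimension $s$ defined by a system. It is a Fano variety and thus rationally connected. A smooth projective variety is \emph{of type $(n,\bd)$} if it has a birational morphism to a smooth complete intersection.

\begin{lem}[Tsen, Lang]\label{L:TL}
Let $L$ be algebraic over a rational function field $k(t_1,\dots,t_r)$, and let $n>\|\bd\|_{r+1}$. Consider a system over $L$ and finitely many vectors in $L^n$. These vectors lie in a finite-dimensional $k$-subspace $\Lambda\subseteq L^n$ on which, by comparison of coefficients, the system becomes a family of forms over $k$ whose degrees are among the $d_i$ and have sum less than $\dim_k\Lambda$.
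\end{lem}
\begin{proof}
Let $e_1,\dots,e_m$ be a basis of a finite extension of $k(t)=k(t_1,\dots,t_r)$ containing all coefficients and coordinates. Let $q\in k[t]$ be a common denominator of the given vectors in this basis. Let $\Lambda$ consist of the vectors with entries $q^{-1}\sum_jP_je_j$, where $P_j\in k[t]$ has degree at most $D$. After multiplication by a fixed polynomial, the values of $f_i$ on $\Lambda$ have coordinates in $k[t]$ of degree at most $d_iD+c$, with $c$ independent of $D$. The sum of the degrees of the resulting forms is at most $m\sum_id_i\binom{d_iD+c+r}{r}$, whereas $\dim_k\Lambda=mn\binom{D+r}{r}$. The quotient tends to $\|\bd\|_{r+1}/n<1$ as $D\to\infty$.
\end{proof}

\begin{prop}\label{P:solvable}
Let $n>\|\bd\|_{r+1}$. For all sufficiently large $p$, every system has a nontrivial zero over every henselian valued field $H$ of residue characteristic $p$ with $\operatorname{trdeg}(Hv/\FF_p)+\dim_\QQ(vH\otimes\QQ)\leq r$.
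\end{prop}
\begin{proof}
Let $H'$ be the henselization of the fraction field of the group ring of $vH$ over $Hv$, with its natural valuation. It has the same residue field and value group as $H$, and transcendence degree at most $r$ over $\FF_p$. By Lemma~\ref{L:TL} and the Chevalley--Warning theorem, every system over $H'$ has a nontrivial zero. For a sequence of fields $H$ with $p\to\infty$, the ultraproducts of the $H$ and of the $H'$ along a nonprincipal ultrafilter are elementarily equivalent, by Theorem~\ref{T:AKE}. So there is no such sequence of counterexamples.
\end{proof}

\section{Degenerations over pseudo-algebraically closed fields}\label{S:pac}

In this section, $k$ is a pseudo-algebraically closed field of characteristic $0$. Thus every geometrically integral $k$-variety has a $k$-point. By \cite[Theorem 19]{KS03}, every smooth projective rationally connected $k$-variety is $R$-connected.

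All varieties in this section are projective. We use the terminology of \cite{KM98}, with prime divisors, $\QQ$-factoriality and extremal rays taken over $k$. A variety $T$ is \emph{of klt type} if $(T,\Delta)$ is klt for some $\QQ$-divisor $\Delta\geq0$. We need four known results on a surjective morphism $g\colon Y\to T$ of varieties.
\begin{enumerate}[(M1)]
\item If $T$ is of klt type and the generic fibre is rationally connected, then the fibre over any point $t\in T$ contains a rationally connected $k(t)$-variety \cite[Theorems 1.2, 1.3]{HX09}. In particular, $Y(k)\to T(k)$ is surjective.
\item If $g_*\cO_Y=\cO_T$, the pair $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is $g$-ample, then $T$ is of klt type \cite[Theorem 0.2]{Amb05} and the generic fibre is rationally connected \cite{Zha06}.
\item A $\QQ$-factorial klt pair $(Y,\Delta)$ has a minimal model program over $T$ which ends with a minimal model if $g$ is birational, and with a Mori fibre space if $K_Y+\Delta$ is not pseudo-effective over $T$ \cite{BCHM10,LM22}.
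\item If $T$ is of klt type, $\dim T\geq1$ and $t\in T(k)$, then there is a birational morphism $T'\to T$ whose reduced fibre over $t$ is a $\QQ$-Cartier prime divisor $E$, and a plt pair $(T',E+\Delta')$ with $\lfloor\Delta'\rfloor=0$ such that $-(K_{T'}+E+\Delta')$ is ample over $T$ \cite[Lemma 1]{Xu14}.
\end{enumerate}
These hold over any field of characteristic $0$. In (M2), one averages a boundary on $T_{\bar k}$ over its conjugates. In (M4), the perturbation which isolates one divisor is applied to prime divisors over $k$, and that divisor is then extracted by (M3).

\begin{lem}\label{L:lift}
Let $Y\to Z$ be a morphism of projective $k$-schemes. Assume that the fibre over every point contains a rationally connected variety over the residue field of that point, and that the fibres over $k$-points are $R$-connected. If $Z$ is $R$-connected, then so is $Y$.
\end{lem}
\begin{proof}
Given $c\colon\PP^1\to Z$, it suffices to find $R$-equivalent points of $Y$ above $c(0)$ and $c(\infty)$. The generic fibre of $Y\times_Z\PP^1\to\PP^1$ contains a rationally connected variety. Let $W$ be a resolution of its closure. By \cite{GHS03}, $W$ is rationally connected, and hence $R$-connected. By (M1), it has $k$-points above $0$ and $\infty$.
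\end{proof}

\begin{thm}\label{T:pac}
Let $g\colon Y\to T$ be a surjective morphism of $k$-varieties of klt type with rationally connected generic fibre. Then $Y_t$ is $R$-connected for every $t\in T(k)$.
\end{thm}
\begin{proof}
If $T$ is a point, then a resolution of $Y$ is $R$-connected, and its $k$-points map onto $Y(k)$ by (M1). We now assume that $\dim T\geq1$ and use induction on $\dim Y$.

Choose $T'$, $E$ and $\Delta'$ as in (M4). The fibre $E$ is geometrically connected. By adjunction and (M2), it is of klt type and rationally connected. Hence it is $R$-connected. Choose a smooth variety $Y_0$ with a birational morphism to $Y$ and a $T$-morphism $g_0\colon Y_0\to T'$ such that $F_0=g_0^{-1}(E)_{\rm red}$ has strict normal crossings. By (M1), $F_0(k)\to Y_t(k)$ is surjective. So it suffices to show that $F_0$ is $R$-connected.

If $g_0$ is not birational, set $\Gamma_0=F_0$. If it is birational, we take it to be a log resolution of $(T',E+\Delta')$, and we let $\Gamma_0$ be the sum of $F_0$, of the strict transform of $\Delta'$, and of the remaining exceptional divisors with a coefficient slightly less than $1$. Since the pair is plt, $K_{Y_0}+\Gamma_0-g_0^*(K_{T'}+E+\Delta')$ is then effective, and its support consists of all exceptional divisors.

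For small $\varepsilon>0$, the pair $(Y_0,\Gamma_0-\varepsilon g_0^*E)$ is klt. We run the program of (M3) for it over $T'$. This is also a program for the dlt pair $(Y_0,\Gamma_0)$. We obtain
\[Y_0\to W_0\leftarrow Y_1\to W_1\leftarrow\dots\leftarrow Y_m\to W_m\]
with $\QQ$-factorial dlt pairs $(Y_i,\Gamma_i)$, where $Y_{i+1}=W_i$ in the divisorial steps. If $g_0$ is not birational, then $Y_m\to W_m$ is a Mori fibre space. If $g_0$ is birational, we set $W_m=T'$; then $Y_m\to W_m$ is small, by the negativity lemma. All $W_i$ are of klt type. Let $F_i\subseteq Y_i$ and $Z_i\subseteq W_i$ be the reduced preimages of $E$. Then $F_i=\lfloor\Gamma_i\rfloor$.

We claim that the fibre $\Phi$ of $Y_i\to W_i$ over any $w\in Z_i(k)$ is $R$-connected. If $i=m$ and $g_0$ is birational, then $F_m\to E$ is a birational morphism of varieties of klt type, and the induction hypothesis applies. In all other cases, $Y_i\to W_i$ contracts an extremal ray.

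In these cases $\Phi$ lies in a single prime component $S$ of $F_i$. This is clear if $\Phi$ is a point. Otherwise, the pullback of $E$ has degree $0$ on the curves in $\Phi$, so some component $S$ which meets $\Phi$ has degree at most $0$ on these curves. Each curve in $\Phi$ which meets $S$ then lies in $S$, and $\Phi\subseteq S$ by connectedness.

Lowering the coefficients of the other components of $F_i$ slightly and using adjunction, we find a klt pair $(S,\Gamma_S)$ with $-(K_S+\Gamma_S)$ ample over $W_i$. Let $S\to S'\to W_i$ be the Stein factorization. As $\Phi$ is geometrically connected, it is, as a set, the fibre of $S\to S'$ over a $k$-point. By (M2), the induction hypothesis applies to $S\to S'$. This proves the claim.

The scheme $Z_m$ is $R$-connected. In the birational case it equals $E$. Otherwise $\dim W_m<\dim Y$, and we apply the induction hypothesis and (M1) to $W_m\to T'$, and then Lemma~\ref{L:lift} to $Z_m\to E$.

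If $Z_i$ is $R$-connected, then so is $F_i$, by the claim, (M1) and Lemma~\ref{L:lift}. If $F_i$ is $R$-connected and $i\geq1$, then so is $Z_{i-1}$, because $F_i(k)\to Z_{i-1}(k)$ is surjective by (M1). Therefore $F_0$ is $R$-connected.
\end{proof}

\begin{cor}\label{C:pac}
Let $L$ be algebraic over $k(t_1,\dots,t_r)$ and let $n>\|\bd\|_{r+1}$. Then any two $L$-points of an $L$-variety of type $(n,\bd)$ are $R$-equivalent.
\end{cor}
\begin{proof}
It suffices to treat a complete intersection $X$. Choose $\Lambda$ as in Lemma~\ref{L:TL}, containing vectors which represent the two points. The nonzero forms obtained on $\Lambda$ define a subscheme $M\subseteq\PP(\Lambda)$. It is a fibre of the universal family of intersections of hypersurfaces of these degrees. The total space and the base of this family are smooth, and the generic fibre is a Fano variety. Hence $M$ is $R$-connected, by Theorem~\ref{T:pac}.

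A morphism $\PP^1_k\to M$ is given by a binary form with coefficients in $\Lambda\subseteq L^n$ which is nonzero at $0$ and at $\infty$. The same binary form defines a morphism $\PP^1_L\to X$ with the corresponding values at $0$ and $\infty$.
\end{proof}

\section{Patching along rational curves}\label{S:patch}

Let $K$ be a complete field, and let $\Pan$ be the Berkovich projective line over $K$, with coordinate $u$. We recall some facts from \cite[\S4.2]{Ber90} and \cite[\S2]{Ber93}; see also \cite[\S\S1--2]{Meh19}.

The local ring $\cO_\zeta$ at a point $\zeta$ of the analytification of a variety is henselian. Its residue field is a henselian valued field, whose completion is denoted by $\cH(\zeta)$. If $\zeta\in\Pan$ comes from a closed point of $\PP^1_K$, then $\cO_\zeta$ is a discrete valuation ring with the same completion as the algebraic local ring. For all other $\zeta\in\Pan$ it is a field containing $K(u)$.

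For each point $\eta\in\Pan$ of type $3$ there are an irreducible $P\in K[u]$ and a number $\rho$, irrational for $K$, such that $\{\eta\}=\{|P|=\rho\}$. Conversely, every such set is a single point of type $3$, and it is an affinoid domain with algebra $\cH(\eta)$. Let $\Sigma$ be a finite nonempty set of points of type $3$. The closures of the connected components of $\Pan\setminus\Sigma$ will be called the \emph{pieces} of $\Sigma$. They are affinoid domains. Each $\eta\in\Sigma$ lies in exactly two pieces, namely $V_\eta^-\subseteq\{|P|\leq\rho\}$ and $V_\eta^+\subseteq\{|P|\geq\rho\}$.

Finite intersections of sets $\{|P|<\rho\}$ and $\{|P|>\rho\}$ form a basis of the topology. By compactness, every open cover of $\Pan$ is therefore refined by the pieces of some $\Sigma$.

The following proof is a non-archimedean counterpart of the gluing of sprays in Oka theory \cite[Chap.~5]{For17}.

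\begin{thm}\label{T:patch}
Let $\cX\to\PP^1_K$ be a morphism of smooth projective $K$-varieties with rationally connected generic fibre $X$. Let $\Sigma$ be as above. For each piece $V$, let $x_V$ be an analytic section of $\cX^\an$ over a neighbourhood of $V$. Assume that
\[x_{V_\eta^-}(\eta)\sim x_{V_\eta^+}(\eta)\quad\text{in }X(\cH(\eta))\quad\text{for all }\eta\in\Sigma.\]
Let $Z\subseteq\PP^1_K$ be a finite closed subscheme. Then $\cX\to\PP^1_K$ has an algebraic section which agrees with $x_V$ on $Z\cap V$ for every piece $V$.
\end{thm}
\begin{proof}
Let $q=\dim X$.

\emph{Step 1: Tubular neighbourhoods.} As $\cX$ is regular, the sections pass through the smooth locus of $\cX\to\PP^1$. Use relative \'etale coordinates and the inverse function theorem. Every $\zeta\in V$ then has a neighbourhood $U$ with an open immersion $s\colon U\times\mathbb D\to\cX^\an$ over $\Pan$, where $\mathbb D$ is a small $q$-dimensional open polydisc and $s(\cdot,0)=x_V$. We may enlarge $\Sigma$, since the hypothesis holds trivially at the new points. So we may assume that each piece $V$ has such an immersion $s_V$ over a neighbourhood of all of $V$. We omit the variable $u$ from the notation.

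\emph{Step 2: Families of rational curves.} Let $\eta\in\Sigma$ and write $s^\pm$ for $s_{V_\eta^\pm}$. The very free curves joining $s^-(0)$ to $s^+(0)$ form a smooth scheme over the henselian valued field $\cO_\eta$. It has an $\cH(\eta)$-point by Proposition~\ref{P:free}, and hence an $\cO_\eta$-point.

Let $w^-,w^+$ be $q$-tuples of coordinates on $\mathbb A^{2q}$. The local ring of $\Pan\times\mathbb A^{2q,\an}$ at $(\eta,0)$ is henselian with residue field $\cO_\eta$. Since evaluation at $0$ and $\infty$ is smooth, the curve lifts to a curve over this ring joining $s^-(w^-)$ to $s^+(w^+)$. So we have an analytic map $C_\eta(w^-,w^+,z)$ to $\cX^\an$ over $\Pan$, defined for $u$ near $\eta$, small $w^\pm$ and all $z$ in the projective line, which equals $s^-(w^-)$ for $z=0$ and $s^+(w^+)$ for $z=\infty$. As $s^\pm$ are open immersions, there is $\delta>0$ such that
\begin{equation}\label{E:ends}
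C_\eta(w^-,w^+,z)=s^\pm\bigl(w^\pm+z^{\mp1}e_\eta^\pm(w^-,w^+,z^{\mp1})\bigr)
\end{equation}
for $u$ near $\eta$ and $|w^-|,|w^+|,|z^{\mp1}|\leq\delta$, where $e_\eta^\pm$ are $q$-tuples of power series converging on this domain. We use the same $\delta$ for all $\eta$.

\emph{Step 3: The equations.} Write $\{\eta\}=\{|P|=\rho\}$. Choose $\rho^-<\rho<\rho^+$, irrational for $K$ and close to $\rho$, and set
\[A_\eta=\{\rho^-\leq|P|\leq\rho^+\},\qquad\{\eta^\pm\}=\{|P|=\rho^\pm\}.\]
We arrange that the $A_\eta$ are disjoint from each other and from $Z$, and that Step~2 applies over $A_\eta$. For a piece $V$, let $V^\flat$ be the affinoid obtained by removing the interiors of the $A_\eta$. The $V^\flat$ and the $A_\eta$ cover $\Pan$, and their only nonempty pairwise intersections are the $\{\eta^\pm\}$.

Let $\mathcal I$ be the ideal sheaf of $Z$. Consider the Banach spaces
\[\mathcal B=\bigoplus_V\mathcal I(V^\flat)^q\oplus\bigoplus_\eta\cO(A_\eta)^{2q},\qquad\mathcal B'=\bigoplus_{\eta,\pm}\cH(\eta^\pm)^q,\]
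and the bounded linear map $\Delta\colon\mathcal B\to\mathcal B'$ which sends $(y_V,w_\eta^-,w_\eta^+)$ to the values of $y_{V_\eta^\pm}-w_\eta^\pm$ at $\eta^\pm$. For each $V$, the union of $V^\flat$ and the adjacent $A_\eta$ is affinoid. Tate's acyclicity theorem for $\mathcal I$ on these unions shows that $\Delta$ is surjective. By the open mapping theorem, there is $c>0$ such that every $\beta\in\mathcal B'$ has a preimage of norm at most $c\|\beta\|$.

Let $0<\varepsilon\leq\delta$. For $z_\eta\in\cO(A_\eta)^\times$ we take a scalar multiple of a high power of $P$ such that $|z_\eta(\eta^-)|\leq\varepsilon$ and $|z_\eta(\eta^+)|\geq\varepsilon^{-1}$. On the ball of radius $\delta$ in $\mathcal B$, let $\Theta$ be the map to $\mathcal B'$ given by the values of
\[z_\eta^{\mp1}e_\eta^\pm(w_\eta^-,w_\eta^+,z_\eta^{\mp1})\]
at $\eta^\pm$. Its norm and its Lipschitz constant are $O(\varepsilon)$, whereas $\Delta$ and $c$ do not depend on $\varepsilon$.

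\emph{Step 4: The solution.} Choose $\varepsilon$ such that $\|\Theta(0)\|\leq\delta/c$ and the Lipschitz constant is at most $1/(2c)$. Set $b_0=0$. Given $b_j$, choose $b_{j+1}$ with
\[\Delta(b_{j+1})=\Theta(b_j),\qquad\|b_{j+1}-b_j\|\leq c\,\|\Theta(b_j)-\Delta(b_j)\|.\]
By induction, $\|b_{j+1}-b_j\|\leq2^{-j}\delta$, so the sequence stays in the ball and converges. Its limit $b=(y_V,w_\eta^\pm)$ satisfies $\Delta(b)=\Theta(b)$.

By \eqref{E:ends}, the sections $s_V(y_V)$ on $V^\flat$ and $C_\eta(w_\eta^-,w_\eta^+,z_\eta)$ on $A_\eta$ agree on the overlaps. They glue to a section over $\Pan$, which is algebraic by GAGA. It agrees with $x_V$ on $Z\cap V$, because $y_V\in\mathcal I(V^\flat)^q$.
\end{proof}

\section{$R$-equivalence on annuli}\label{S:annuli}

In this section we show that the $R$-equivalence class of a point moving on an annulus is periodic, with a period depending only on $(n,\bd)$. For a complete field $H$ and $\rho$ irrational for $H$, let $H_\rho$ be the completion of $H(\xi)$ for the Gauss norm with $|\xi|=\rho$. It has residue field $Hv$ and value group $vH\oplus\ZZ\log\rho$. For a finite extension $H'/H$ we have $H'_\rho=H'\otimes_HH_\rho$.

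\begin{lem}\label{L:bounded}
There is an integer $m_0$, depending only on $(n,\bd)$, with the following property. Let $H$ be a complete field with dense value group and residue characteristic $p>m_0$, let $\rho$ be irrational for $H$, and let $Y$ be an $H$-variety of type $(n,\bd)$. Then any two points of $Y(H_\rho)$ become $R$-equivalent over $H'_\rho$ for some extension $H'/H$ of degree at most $m_0$.
\end{lem}
\begin{proof}
We may assume that $Y$ is defined by a system $f_1,\dots,f_s$. Represent the points by vectors $x,y$. They are joined by two lines as soon as there is a vector $z\neq0$ with $f_i(Tx+z)=f_i(Ty+z)=0$ identically in $T$, for all $i$. These are homogeneous equations in $z$ whose degrees have sum at most
\[\sum_i\bigl(2(1+\dots+(d_i-1))+d_i\bigr)=\|\bd\|_2<n.\]
Suppose that no $m_0$ guarantees a nontrivial solution. An ultraproduct of counterexamples gives henselian fields $H^*\subseteq H_\rho^*$ of residue characteristic $0$, and such equations with no nontrivial solution over the compositum $\Omega$ of $H_\rho^*$ and an algebraic closure of $H^*$.

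The residue field of $\Omega$ is algebraically closed. The value group $\Gamma$ of $\Omega$ lies in the ultrapower $\RR^*$ and contains the divisible group $\Gamma'=\QQ\cdot vH^*$, which is dense in $\RR^*$. Thus $\Gamma$ is regularly dense. It is torsion over its subgroup $\Gamma'+vH_\rho^*\simeq\Gamma'\oplus\ZZ^*$, so $[\Gamma:\ell\Gamma]\leq\ell$ for each prime $\ell$. Some dense subgroup of $\QQ$ containing $\ZZ$ has the same indices. By Theorem~\ref{T:AKE}, $\Omega$ is elementarily equivalent to an algebraic extension of $\overline\QQ(t)$. By Tsen's theorem the equations have a nontrivial solution over $\Omega$, a contradiction.
\end{proof}

We set $m_1=(m_0!)^2$ and $N_0=m_1!$.

\begin{prop}\label{P:annulus}
Let $H$ be a complete field with dense value group and residue characteristic $p>m_1$. Let $Y$ be an $H$-variety of type $(n,\bd)$.
\begin{enumerate}[$(a)$]
\item Let $A=\{r_1<|\xi|<r_2\}$ with $0\leq r_1<r_2\leq\infty$, and let $\varphi\colon A\to Y^\an$ be analytic. If $\xi_0,\xi_1\in A(H)$ and $\xi_1/\xi_0\in H^{\times N_0}$, then $\varphi(\xi_0)\sim\varphi(\xi_1)$.
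\item If $\varphi$ is an analytic map from the open unit disc to $Y^\an$, then $\varphi(\xi)\sim\varphi(0)$ for all $\xi\in\fm_H$.
\end{enumerate}
\end{prop}
\begin{proof}
$(a)$ Choose $\rho>1$, irrational for $H$, such that $\rho^{\pm1}|\xi_0|$ and $\rho^{\pm1}|\xi_1|$ lie in $(r_1,r_2)$. Set $\lambda=\rho^{1/(4N_0)}$. As $vH$ is dense, we can pass from $\xi_0$ to $\xi_1$ by successive multiplications by $N_0$th powers of absolute value in $[\lambda^{-1},\lambda]$, with monotone absolute values along the way. After rescaling, we may therefore assume that $\xi_0=1$, that $\xi_1=w^{N_0}\neq1$ with $\lambda^{-1}\leq|\xi_1|\leq\lambda$, and that $A$ contains $\{\rho^{-1}\leq|\xi|\leq\rho\}$.

Let $\eta_\pm$ be the points $\{|\xi|=\rho^{\pm1}\}$. By Lemma~\ref{L:bounded} there is a Galois extension $H'/H$ of degree $m\leq m_1$ such that
\begin{equation}\label{E:boundary}
\varphi(\eta_\pm)\sim\varphi(1)\quad\text{over }H'\otimes_H\cH(\eta_\pm).
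\end{equation}
As $p>m$, the ramification group of $H'/H$ is trivial. So for each automorphism $\sigma\neq1$ there is $\alpha\in H'^\times$ with $|\sigma\alpha-\alpha|=|\alpha|$. Since $vH$ is dense, it follows that $\{\alpha\in\cO_{H'}:|\sigma\alpha-\alpha|<\lambda^{-1}\}$ is a proper $\cO_H$-submodule of $\cO_{H'}$. These $m-1$ submodules do not cover $\cO_{H'}$, because $Hv$ has more than $m$ elements. Hence there is a nonzero $\theta\in\cO_{H'}$ whose $m$ conjugates have mutual distances at least $\lambda^{-1}$. We set $c=w^{N_0/m}$ and
\[h(u)=\prod_\sigma\frac{u-c\,\sigma\theta}{u-\sigma\theta}\in H(u).\]
Then $h(\infty)=1$ and $h(0)=\xi_1$.

Let $\zeta\neq\infty$ be a point of the Berkovich line over $H$ such that $H'$ does not embed into $\cH(\zeta)$. By Krasner's lemma, $|u-\sigma\theta|$ and $|u-c\,\sigma\theta|$, computed in an algebraic closure of $\cH(\zeta)$, are at least $\lambda^{-2}$. They are equal if $|u|>\lambda$, and at most $\lambda$ otherwise. Hence
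\[\rho^{-1}<\lambda^{-3m}\leq|h(\zeta)|\leq\lambda^{3m}<\rho.\]
So $H'$ embeds into $\cH(\zeta)$ for every $\zeta$ in $\Sigma=h^{-1}(\{\eta_-,\eta_+\})$, which is a finite set of points of type $3$.

On the pieces of $\Sigma$ where $\rho^{-1}\leq|h|\leq\rho$ we take the map $\varphi\circ h$. On the other pieces we take the constant map $\varphi(1)$. By \eqref{E:boundary}, Theorem~\ref{T:patch} applies to $Y\times\PP^1$ with $Z=\{0,\infty\}$. It gives a morphism $\PP^1_H\to Y$ with values $\varphi(\xi_1)$ at $0$ and $\varphi(1)$ at $\infty$.

$(b)$ Let $\xi\neq0$ and $0<|w|<1$. By $(a)$ we have $\varphi(\xi)\sim\varphi(\xi w^{jN_0})$ for all $j\geq0$. These points tend to $\varphi(0)$, whose class is open by Proposition~\ref{P:free}.
\end{proof}

\section{Comparison of fibres in a family}\label{S:compare}

In this section we fix a morphism $\pi\colon\cY\to B$ of smooth projective schemes over $\ZZ[1/M]$, for some $M\geq1$. We further fix relative strict normal crossings divisors $D=\sum_{i\in I}D_i$ on $B$ and $E=\sum_{j\in S}E_j$ on $\cY$ with $E=\pi^{-1}(D)$ as sets. We assume that $\pi$ is \emph{log smooth}, that is, the map $\pi^*\Omega^1_B(\log D)\to\Omega^1_\cY(\log E)$ is locally split injective. All valued fields in this section have residue characteristic larger than $M$ and $m_1$.

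Write $\pi^*D_i=\sum_ja_{ij}E_j$. For any abelian group $G$, this matrix defines a homomorphism $a\colon G^S\to G^I$. For $J\subseteq S$ we view $G^J$ as a subgroup of $G^S$. We fix a positive multiple $N$ of $N_0$ which annihilates the torsion subgroup of $\ZZ^I/a(\ZZ^J)$ for every $J$.

Let $H$ be a valued field. A point $z\in(\cY\setminus E)(H)$ has a reduction $\bar z\in\cY(Hv)$, and we set $J(\bar z)=\{j\in S:\bar z\in E_j\}$. Let $y_j$ be a local equation of $E_j$ at $\bar z$. If $z'$ is another such point with the same reduction, we set
\[\delta(z,z')=\bigl(y_j(z)/y_j(z')\bigr)_{j\in J(\bar z)}\in G_H^{J(\bar z)}.\]
This does not depend on the local equations. Using local equations $t_i$ of the $D_i$, we define in the same way $\delta(b,b')\in G_H^I$ for points $b,b'\in(B\setminus D)(H)$ with the same reduction. We also set $\tau(b)=(v(t_i(b)))_{i\in I}$. Note that $a(\delta(z,z'))=\delta(\pi z,\pi z')$.

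Now let $H$ be complete, let $b\in(B\setminus D)(H)$, let $\bar z\in\cY(Hv)$ lie above $\bar b$, and write $J=J(\bar z)$. Complete the $y_j$ with $j\in J$ by units to a system $y$ of \'etale coordinates at $\bar z$. Likewise complete the equations of the $D_i$ through $\bar b$ by units to \'etale coordinates $t_1,\dots,t_l$ at $\bar b$. The coordinates $y$ identify the set of points of $\cY_H^\an$ reducing to $\bar z$ with an open unit polydisc $\mathbb D$, with centre $y^0$ say. We set
\[\Omega=\{y\in\mathbb D:|t_i(\pi y)/t_i(b)-1|<1\text{ for }1\leq i\leq l\}.\]
Each $t_i\circ\pi$ is a unit times a monomial in the $y_j$ with $j\in J$. Hence membership of $y\in\mathbb D$ in $\Omega$ depends only on $a((y_j)_{j\in J})$ modulo $1$-units.

The next lemma is an analytic form of the logarithmic Hensel lemma of \cite[Sect.~3]{Den16}.

\begin{lem}\label{L:hensel}
There is an analytic map $\psi\colon\Omega\to\cY_b^\an\cap\mathbb D$ which is the identity on $\cY_b^\an\cap\mathbb D$ and multiplies each coordinate by a $1$-unit.
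\end{lem}
\begin{proof}
By log smoothness, the matrix $(\partial\log(t_i\circ\pi)/\partial\log y_j)$ has $l$ columns which form an invertible matrix at $\bar z$. Let $e$ be an $l$-tuple indexed by these columns, and let $y*e$ arise from $y$ by multiplying the corresponding coordinates by $1+e_j$. The functions
\[\Phi_i(y,e)=\frac{t_i(\pi(y*e))}{t_i(\pi y)}-1\qquad(1\leq i\leq l)\]
are power series over $\cO_H$ in $y-y^0$ and $e$. They vanish for $e=0$, and their Jacobian with respect to $e$ is invertible over $\cO_H$ at the origin. So $\Phi(y,\cdot)$ has an inverse $\Psi(y,\cdot)$, given by power series over $\cO_H$ with $\Psi(y,0)=0$. For $y\in\Omega$ set
\[\psi(y)=y*\Psi\bigl(y,(t_i(b)/t_i(\pi y)-1)_i\bigr).\]
Then $t_i(\pi\psi(y))=t_i(b)$ for all $i$, whence $\pi\psi(y)=b$. The other assertions are clear from the formula.
\end{proof}

\begin{lem}\label{L:fibre}
Assume that $vH$ is dense and that $\cY_b$ is of type $(n,\bd)$. Let $z_1,z_2\in\cY_b(H)$ have reduction $\bar z$. If $\delta(z_1,z_2)=w^N$ for some $w\in G_H^J$ with $a(w)=1$, then $z_1\sim z_2$.
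\end{lem}
\begin{proof}
Write $\ZZ^J=\ker(a|_{\ZZ^J})\oplus C$, and accordingly $w=w'w''$. Then $a(w'')=1$. By the elementary divisor theorem and the choice of $N$, we get $w''^N=1$. So we may assume that $w$ is represented by $\prod_\mu c_\mu^{\lambda_\mu}$, where $c_\mu\in H^\times$ and the $\lambda_\mu$ form a basis of $\ker(a|_{\ZZ^J})$.

The vectors $(v(y_j(z_1)))_{j\in J}$ and $(v(y_j(z_2)))_{j\in J}$ lie in the open convex set $\RR_{>0}^J$. As $vH$ is dense, we can split each $c_\mu$ into many factors of nearly equal small value. We can thus pass from $y(z_2)$ to $y'=y(z_2)\prod_\mu c_\mu^{N\lambda_\mu}$ by steps of the form $y\mapsto y\,c^{N\lambda_\mu}$, keeping the vector of values close to the segment between its end points. All intermediate points then lie in $\Omega(H)$. For each step, the set of $\xi$ with $y\,\xi^{\lambda_\mu}\in\Omega$ is an open annulus containing $1$ and $c^N$. Proposition~\ref{P:annulus}~$(a)$, applied to $\xi\mapsto\psi(y\,\xi^{\lambda_\mu})$, gives $z_2\sim\psi(y')$.

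The coordinates of $y'$ and $y(z_1)$ differ by $1$-units. Multiplying a single coordinate by $1+\xi$ with $|\xi|<1$ defines a disc in $\Omega$. Hence $\psi(y')\sim z_1$, by Proposition~\ref{P:annulus}~$(b)$.
\end{proof}

We now compare two fibres. Let $L$ be a complete field, let $b,b'\in(B\setminus D)(L)$ have the same reduction, and let $c\in G_L^I$ satisfy $\delta(b,b')=c^N$. For a complete extension $H$ of $L$, we call $z\in\cY_b(H)$ and $z'\in\cY_{b'}(H)$ \emph{related} if $\bar z=\bar z'$ and
\[\delta(z,z')=w^N\quad\text{for some }w\in G_H^{J(\bar z)}\text{ with }a(w)=c.\]

\begin{prop}\label{P:transfer}
Assume that $\cY_b$ and $\cY_{b'}$ are of type $(n,\bd)$ and that the following holds:
\begin{itemize}
\item[$(*)$] For every $J\subseteq S$ and every $\gamma\in\RR_{>0}^J$ with $a(\gamma)=\tau(b')$, there is $w\in G_L^J$ with $a(w)=c$ and $\gamma+Nv(w)\in\RR_{>0}^J$.
\end{itemize}
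Let $x_1,x_2\in\cY_b(L)$ be related to $x_1',x_2'\in\cY_{b'}(L)$, respectively. If $x_1'\sim x_2'$, then $x_1\sim x_2$.
\end{prop}
\begin{proof}
By Proposition~\ref{P:free} there is $g\colon\PP^1_L\to\cY_{b'}$ with $g(0)=x_1'$ and $g(\infty)=x_2'$. Let $\Pan$ be the Berkovich line over $L$.

For each $\zeta\in\Pan$, some point of $\cY_b(\cH(\zeta))$ is related to $g(\zeta)$. Indeed, take coordinates $y$ as above at the reduction $\bar z$ of $g(\zeta)$, and apply $(*)$ to $J=J(\bar z)$ and $\gamma=(v(y_j(g(\zeta))))_{j\in J}$. Multiplying $y(g(\zeta))$ by a representative of $w^N$ gives a point of $\Omega$, and its image under $\psi$ is as required. For $\zeta=0,\infty$ we choose $x_1,x_2$ instead.

Being related to $g(\zeta)$ is an open condition on $\cY_b(\cH(\zeta))$. So we may choose the point over the residue field of $\cO_\zeta$, and then lift it to the henselian ring $\cO_\zeta$. This gives an analytic map $z_\zeta$ from a neighbourhood $U_\zeta$ of $\zeta$ to $\cY_b^\an$.

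We claim that, after shrinking $U_\zeta$, the points $z_\zeta(\zeta')$ and $g(\zeta')$ are related for all $\zeta'\in U_\zeta$. Represent the entries of the tuple $w$ which relates them at $\zeta$ by invertible functions $w_j$ on $U_\zeta$, and set $w_j=1$ for $j\notin J$. The condition $a(w(\zeta'))=c$ is open in $\zeta'$. Cover $\cY$ by finitely many affine open sets $W$ on which every $E_j$ has an equation $y_j$. The set of $\zeta'$ such that $g(\zeta')$ reduces into $W$ is closed. On this set, the remaining conditions say that $z_\zeta(\zeta')\in W_L^\an$ and that
\[|f(z_\zeta)-f(g)|<1,\qquad|y_j(g)|<1\ \ (j\in J),\qquad\Bigl|\frac{y_j(z_\zeta)}{y_j(g)w_j^N}-1\Bigr|<1\ \ (j\in S)\]
hold at $\zeta'$, where $f$ runs through a finite set of generators of $\cO(W)$. These conditions are relatively open. A set whose trace on each member of a finite closed cover is relatively open is itself open. This proves the claim.

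Remove $0$ from all $U_\zeta$ with $\zeta\neq0$, and $\infty$ from all $U_\zeta$ with $\zeta\neq\infty$. Choose $\Sigma$ such that each piece lies in some $U_\zeta$, and take $z_\zeta$ on that piece. At $\eta\in\Sigma$ we obtain two points related to $g(\eta)$, by tuples $w_1$ and $w_2$ say. The value group of $\cH(\eta)$ is dense. By Lemma~\ref{L:fibre}, applied with $w=w_1/w_2$, the two points are $R$-equivalent. Theorem~\ref{T:patch} now gives a morphism $\PP^1_L\to\cY_b$ with values $x_1$ at $0$ and $x_2$ at $\infty$.
\end{proof}

\section{$R$-equivalence over fields with finite residue field}

\begin{thm}\label{T:local}
Let $r\in\{1,2\}$ and $n>\|\bd\|_{r+1}$. For all sufficiently large primes $p$ the following holds. If $L$ is a complete field with finite residue field of characteristic $p$ and with $vL\simeq\ZZ^r$ as a group, then every smooth complete intersection over $L$ is $R$-connected.
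\end{thm}
\begin{proof}
Rational points exist for large $p$, by Proposition~\ref{P:solvable}. Suppose that there are fields $L^{(\nu)}$ as in the statement, with residue characteristics tending to infinity, and smooth complete intersections $X^{(\nu)}$ over them with more than one class. Fix a nonprincipal ultrafilter, and let $L^*$ and $X^*$ be the ultraproducts. The field $L^*$ is henselian. Its residue field $k$ has characteristic $0$ and is pseudo-algebraically closed, by the Lang--Weil estimates. Write $\Gamma=vL^*$ and $G=G_{L^*}$.

\emph{Step 1: A small elementary subfield.} Choose a basis of $vL^{(\nu)}$ consisting of positive elements. If $r=2$, we arrange that the ratio of the two basis elements tends to $\sqrt2$. This is possible because the orbit of an irrational number under $\mathrm{GL}_2(\ZZ)$ is dense in $\RR$. The bases give elements $v(\alpha_1),\dots,v(\alpha_r)$ of $\Gamma$, with $\alpha_i\in L^*$. Let $\Gamma_0$ be the subgroup which they generate. Then $\Gamma/\Gamma_0\simeq(\ZZ^*/\ZZ)^r$ is a $\QQ$-vector space.

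The inclusion $\Gamma_0\subseteq\Gamma$ is elementary. For $r=1$ it is the inclusion of $\ZZ$ in its ultrapower. For $r=2$ we have $\Gamma_0\simeq\ZZ+\ZZ\sqrt2$ as ordered groups, and Theorem~\ref{T:AKE}~$(b)$ applies.

Lift $k$ to a subfield of $\cO_{L^*}$, and let $L_0\subseteq L^*$ be the henselization of $k(\alpha_1,\dots,\alpha_r)$. It has residue field $k$ and value group $\Gamma_0$. By Theorem~\ref{T:AKE}~$(a)$ it is an elementary valued subfield of $L^*$. With $G_0=G_{L_0}$ we have $G/G_0\simeq\Gamma/\Gamma_0$.

\emph{Step 2: A log smooth family.} The variety $X^*$ is defined over the field generated over $\QQ$ by the coefficients of its equations. So it comes from the generic fibre of a morphism of projective $\QQ$-varieties. By weak toroidalization \cite[Theorem 1.1]{ADK13}, this morphism becomes, after projective birational modifications of source and target, a toroidal and hence log smooth morphism $\pi\colon\cY\to B$ of smooth projective varieties with strict normal crossings boundaries.

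Let $D$ be the boundary of $B$, and let $E=\pi^{-1}(D)_{\rm red}$, which is part of the boundary of $\cY$. The map on logarithmic differentials factors through $\Omega^1_\cY(\log E)$, so $\pi$ is also log smooth for $D$ and $E$. Spreading out over some $\ZZ[1/M]$, we are in the setting of Section~\ref{S:compare}, whose notation we use.

Over a dense open set $B^\circ\subseteq(B\setminus D)_\QQ$, each fibre of $\pi$ maps birationally to the corresponding smooth complete intersection. The inclusion $\QQ(B)\subseteq L^*$ defines a point $b=(b^{(\nu)})\in B^\circ(L^*)$. For almost all $\nu$, the fibre $\cY_{b^{(\nu)}}$ maps birationally to $X^{(\nu)}$, and so it has points $x_1^{(\nu)}\not\sim x_2^{(\nu)}$. These define $x_1,x_2\in\cY_b(L^*)$.

\emph{Step 3: A second fibre, defined over $L_0$.} Fix local equations of the $D_i$ at $\bar b$, and let $t\in G^I$ be their values at $b$. For $\mu=1,2$, fix local equations of the $E_j$ through $\bar x_\mu$, and let $y_\mu\in G^{J(\bar x_\mu)}$ be their values at $x_\mu$. Then $t\equiv a(y_\mu)$ modulo $G_0$. As $G/G_0$ is divisible, there are $h\in G^I$ and $g_\mu\in G^{J(\bar x_\mu)}$ with $t\equiv h^N$ and $y_\mu\equiv g_\mu^N$ modulo $G_0$.

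Let $\mathcal J(b)$ be the set of $J\subseteq S$ such that $\tau(b)=a(\gamma)$ for some $\gamma\in(\Gamma\otimes\QQ)_{>0}^J$. Membership in $\mathcal J(b)$ is expressed by finitely many linear equations and inequalities in $\tau(b)$ with integer coefficients. For each $J\in\mathcal J(b)$, choose such a $\gamma$, and choose $h_J\in G^J$ with $Nv(h_J)\equiv\gamma$ modulo $\Gamma_0\otimes\QQ$. We take the $j$th entry of $h_J$ to be $1$ whenever $\gamma_j\in\Gamma_0\otimes\QQ$. If $r=1$, then the values of the other entries exceed all elements of $\Gamma_0$.

Since $G/G_0$ is torsion-free, the tuples
\begin{equation}\label{E:constants}
th^{-N},\qquad y_\mu g_\mu^{-N},\qquad h\,a(g_\mu)^{-1},\qquad h\,a(h_J)^{-1}
\end{equation}
have all their entries in $G_0$. As $L_0$ is an elementary subfield of $L^*$, there are $b'\in B^\circ(L_0)$, points $x_1',x_2'\in\cY_{b'}(L_0)$ and tuples $h',g_\mu',h_J'$ over $G_0$ with the following first-order properties:
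\begin{itemize}
\item $b',x_1',x_2'$ have the same reductions as $b,x_1,x_2$, and $\mathcal J(b')=\mathcal J(b)$;
\item the tuples \eqref{E:constants} formed with the primed data equal those formed with the original data;
\item $h_J'$ has the entry $1$ wherever $h_J$ does.
\end{itemize}
Set $c=h/h'$, $w_\mu=g_\mu/g_\mu'$ and $w_J=h_J/h_J'$. Then
\[\delta(b,b')=c^N,\qquad\delta(x_\mu,x_\mu')=w_\mu^N,\qquad a(w_\mu)=a(w_J)=c.\]
If $r=1$, then moreover all entries of $v(w_J)$ are nonnegative. By Corollary~\ref{C:pac}, the points $x_1'$ and $x_2'$ are joined by a chain of rational curves over $L_0$.

\emph{Step 4: Conclusion.} Represent the new data, including this chain, by sequences. For almost all $\nu$, the relations just listed hold over $L=L^{(\nu)}$, and the residue characteristic exceeds $M$ and $m_1$. Fix such an index and drop it from the notation. Then $x_\mu$ is related to $x_\mu'$, and $x_1'\sim x_2'$.

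It remains to check $(*)$. Let $\gamma\in\RR_{>0}^J$ with $a(\gamma)=\tau(b')$. Then $J\in\mathcal J(b')=\mathcal J(b)$. If $r=1$, we take $w=w_J$. If $r=2$, then $vL$ is dense. As $w$ runs through $w_J\cdot(\ker(a|_{\ZZ^J})\otimes G_L)$, the vectors $\gamma+Nv(w)$ are therefore dense in $\{\gamma'\in\RR^J:a(\gamma')=\tau(b)\}$. This affine space meets $\RR_{>0}^J$, because $J\in\mathcal J(b)$. So $(*)$ holds in both cases, and Proposition~\ref{P:transfer} gives $x_1\sim x_2$. This is a contradiction.
\end{proof}

\section{Function fields of $p$-adic curves}

For the function field $F$ of a smooth projective curve and a closed point $Q$ of that curve, we denote by $F_Q$ the completion of $F$ at $Q$.

\begin{thm}\label{T:main}
Let $n>d_1^3+\dots+d_s^3$. There exists $p_0$, depending only on $(n,\bd)$, such that the following holds for all primes $p>p_0$. Let $F$ be a $p$-adic function field, and let $X\subseteq\PP^{n-1}_F$ be a smooth complete intersection of hypersurfaces of degrees $d_1,\dots,d_s$. Then $X(F)\neq\emptyset$. Moreover, $X(F)$ is dense in $\prod_QX(F_Q)$, where $Q$ runs through the closed points of the curve.
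\end{thm}
\begin{proof}
Take $p_0$ so large that Proposition~\ref{P:solvable} and Theorem~\ref{T:local} hold for $r=2$ and all $p>p_0$. Set $K=\QQ_p$, and let $X'$ be the Weil restriction of $X$ from $F$ to $K(u)$. Geometrically it is a product of conjugates of $X$, so it is smooth, projective and rationally connected. Choose a model $\cX\to\PP^1_K$ of $X'$ with $\cX$ smooth and projective. For a field $H\supseteq K(u)$, write $F\otimes_{K(u)}H=\prod_jH_j$ as a product of fields. Then $X'(H)=\prod_jX(H_j)$, compatibly with $R$-equivalence.

Let $\zeta\in\Pan$. If $\zeta$ is a closed point of $\PP^1_K$, let $H$ be the completion of $K(u)$ at that point. Each $H_j$ is then a field of Laurent series over a $p$-adic field, and so it has a henselian valuation with finite residue field and value group $\ZZ^2$. For any other $\zeta$, let $H=\cH(\zeta)$. By Abhyankar's inequality we then have
\[\operatorname{trdeg}(H_jv/\FF_p)+\dim_\QQ(vH_j\otimes\QQ)\leq2.\]
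In both cases $X'(H)\neq\emptyset$, by Proposition~\ref{P:solvable}. The fraction field of $\cO_\zeta$ is henselian with completion $H$, so its points on $X'$ are dense in $X'(H)$. By properness, each of them defines a section of $\cX^\an$ over a neighbourhood $U_\zeta$ of $\zeta$.

Choose one such section for every $\zeta$. At finitely many given closed points, we choose them to approximate given local points, and we remove each of these closed points from all the other $U_\zeta$. Let $\Sigma$ be such that each piece lies in some $U_\zeta$, and take the corresponding section on that piece.

Let $\eta\in\Sigma$ and $H=\cH(\eta)$. As $\eta$ is of type $3$, each $H_j$ is a finite extension of a field $K_\rho$. It is thus complete, with finite residue field and value group isomorphic to $\ZZ^2$. By Theorem~\ref{T:local}, all points of $X'(H)$ are $R$-equivalent. Hence Theorem~\ref{T:patch} applies, with $Z$ any infinitesimal neighbourhood of the given closed points. It yields a point of $X'(K(u))=X(F)$ with the required approximation.
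\end{proof}

\begin{cor}\label{C:forms}
For every $d$ there exists $p_0(d)$ such that, for $p>p_0(d)$, every nonsingular form of degree $d$ in more than $d^3$ variables over a $p$-adic function field has a nontrivial zero.
\end{cor}
\begin{proof}
We may assume that $d\geq2$. By Bertini's theorem, the restriction of the form to a general subspace of dimension $d^3+1$ is nonsingular. Apply Theorem~\ref{T:main} with $s=1$ and $n=d^3+1$.
\end{proof}

Neither the number of variables nor the restriction on $p$ can be improved in general.

\begin{exs}\label{E:sharp}
Let $f_1$ be a form of degree $d$ in $m$ variables over $\QQ_p$ with no nontrivial zero. Using $d$ disjoint sets of variables, set $f=\sum_{j=0}^{d-1}u^jf_1(x_j)$. On primitive vectors over $\QQ_p[\![u]\!]$, the $u$-adic value of $f$ is less than $d$. Let $g$ be a nonsingular form of degree $d$ in the same $dm$ variables over $\QQ_p$. Then $f+\lambda u^dg$ has no nontrivial zero over $\QQ_p(u)$ for any $\lambda\in\QQ_p$, and it is nonsingular for all but finitely many $\lambda$.

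$(1)$ Let $f_0$ be the norm form of the unramified extension of $\QQ_p$ of degree $d$, and take $f_1=\sum_{i=0}^{d-1}p^if_0(x_i)$. For every $p$ and $d$, we obtain a nonsingular form in $d^3$ variables over $\QQ_p(u)$ with no nontrivial zero.

$(2)$ Take for $f_1$ the form of Terjanian \cite{Ter66}. We obtain a nonsingular quartic form in $72>4^3$ variables over $\QQ_2(u)$ with no nontrivial zero.
\end{exs}

Over a $p$-adic field, the case of singular forms follows from that of nonsingular forms by compactness. Over a function field, the same argument would need a bound on the height of a zero which is uniform as the form degenerates. Theorem~\ref{T:patch} gives no such bound. The following part of Question~\ref{Q:main} thus remains.

\begin{qu}
Does Corollary~\ref{C:forms} also hold for singular forms?
\end{qu}

\end{document}
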